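\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\epsilon}
\newcommand{\tN}{\tilde N}
\newcommand{\tW}{\tilde W}
\newcommand{\tD}{\tilde\Delta}

\title{The extremal threshold for Strong Cosmic Censorship\\ in Kerr-Newman-de Sitter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Numerical work indicates that a massless scalar field on Kerr-Newman-de Sitter violates Christodoulou's Strong Cosmic Censorship (SCC) inside a surface in parameter space set by the eikonal photon sphere modes. We locate the transition analytically in the extremal limit, for black holes of every size. With $y_+=r_+/r_c$ and $\tan\Theta=a/Q$, it lies at $\sin^2\Theta=(1-y_+)(1+3y_+)/(4+8y_+)$. Below this curve we determine all quasinormal modes whose decay rate is comparable to the surface gravity, with no restriction on frequency or angular numbers. This proves that the spectral gap $\beta$, in units of the Cauchy horizon surface gravity, tends to $1$. The criterion $\beta>1/2$ for SCC violation therefore holds on an open set. Above the curve we prove that $\beta<1/2$ for all distances to extremality outside a set of logarithmic density zero. This includes black holes inside the eikonal surface, which is thus not the exact boundary. We also prove scalar mode stability for all subextremal Kerr-Newman-de Sitter black holes.
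\end{abstract}

\section{Introduction}

A charged or rotating black hole contains a Cauchy horizon, past which initial data no longer fix the solution. Christodoulou's formulation of Strong Cosmic Censorship (SCC) asks that generic perturbations be too singular there to be continued as weak solutions \cite{Chr}. For a linear scalar field on a de Sitter black hole the question is decided by one number, $\beta$. It is the spectral gap of the quasinormal modes (QNMs) divided by the surface gravity $\kappa_-$ of the Cauchy horizon. SCC is violated if $\beta>1/2$ and respected if $\beta<1/2$ \cite{HV,CCDHJ,DERS}.

Numerically, near-extremal Reissner-Nordstr\"om-de Sitter (RNdS) black holes have $\beta>1/2$ \cite{CCDHJ}, while Kerr-dS black holes do not \cite{DERS}. The Kerr-Newman-de Sitter (KNdS) family connects the two. Casals and Marinho studied a slice of it \cite{CM}, and Davey, Dias and Sola Gil scanned all three parameters \cite{DDS}. The latter concluded that, for $r_+/r_c\geq0.1$, the two regimes are separated by the surface $\beta_{\rm eik}=1/2$, where $\beta_{\rm eik}$ comes from the co-rotating photon sphere modes with $m=\ell\to\infty$. Their scan is dense for $\sqrt{r_-/r_+}\leq0.98$ and sparser beyond. More recently, gravito-electromagnetic QNMs of KNdS were computed numerically in \cite{Sarkar}, and the near-extremal limit of the Teukolsky equation was studied with Heun connection formulas in \cite{Furugori}.

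A single slowly damped mode enforces SCC, but a violation is a statement about infinitely many modes. To our knowledge, $\beta>1/2$ has not been proved for any KNdS black hole, RNdS included. The closest result is due to Hintz \cite{HintzNE}, who located all QNMs of near-extremal RNdS with $|\omega|=O(\kappa_-)$, after an existence result of Joykutty \cite{Joy}. Hintz conjectured that no other QNMs have $\Im\omega\geq-O(\kappa_-)$, and left the rotating case as an open problem.

In this paper we treat a neutral, massless, minimally coupled scalar field on near-extremal KNdS. Let $y_+=r_+/r_c$, $\tan\Theta=a/Q$ and $\sigma=1-r_-/r_+$, and define $\Theta_\star(y_+)$ by
\begin{equation}\label{star}
\sin^2\Theta_\star=\frac{(1-y_+)(1+3y_+)}{4(1+2y_+)} .
\end{equation}
For every $0<y_+<1$ we prove the following as $\sigma\to0$.
\begin{itemize}
\item If $\Theta<\Theta_\star$, all non-constant QNMs with $\Im\omega\geq-O(\kappa_-)$ are near-horizon modes, and $\beta\to1$ (Theorem~\ref{T1}). For $\Theta=0$ this is the massless case of Hintz's conjecture.
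\item If $\Theta>\Theta_\star$, then $\limsup\beta\leq1/2$, and $\beta<1/2$ outside a set of $\sigma$ of logarithmic density zero (Theorem~\ref{T2}).
\item In an explicit band above $\Theta_\star$ one has $\beta_{\rm eik}>1/2$ for all small $\sigma$. So there are black holes inside the eikonal surface that respect SCC (Corollary~\ref{C1}).
\end{itemize}

Several ingredients have appeared before. The curve \eqref{star} is, in other variables, the critical rotation above which Hod found eikonal modes with damping of order $\kappa_+$ \cite{Hod}. Casals and Marinho observed that it is also where the near-horizon weights turn complex and the dominant family changes \cite{CM}. The near-horizon frequencies were derived in \cite{CM,DDS} from an ad hoc boundary condition far from the horizon. Theorem~\ref{T2} rests on log-periodic `wiggles' of these frequencies. Such wiggles are known in Kerr \cite{Yang} and for charged fields, where they produce violations of SCC \cite{DRS,CM}. Ref.~\cite{CM} remarks that a violation requires the wiggles of different modes to synchronise. Here infinitely many modes wiggle, and we show that they almost never do so.

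We also need to exclude growing modes, as well as real modes of the extremal black hole. Hintz recently proved mode stability for subextremal Kerr-dS \cite{HintzMS}. We follow his plan of comparing the sign of $\Re(\bar\chi\chi')$ obtained from the two horizons and then deforming to $a=0$. We obtain the sign differently, from a convexity property in the spirit of Hartman's monotonicity theorems \cite{Hartman}. This argument also covers charged and extremal backgrounds.

Section~\ref{S2} sets up the problem. Section~\ref{S3} constructs the near-horizon modes, and section~\ref{S4} excludes all others. Section~\ref{S5} contains the results on SCC, and section~\ref{S6} says what remains open. Appendix~\ref{A1} proves three ODE lemmas, and appendix~\ref{A2} expands $\beta_{\rm eik}$ near extremality. No numerical input is used.

\section{Scalar perturbations of the Kerr-Newman-de Sitter black hole}\label{S2}

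\subsection{The black hole and its spherical polar parametrisation}

With $\Sigma=r^2+a^2\cos^2\theta$, $\Xi=1+a^2/L^2$ and $\Delta_\theta=1+(a^2/L^2)\cos^2\theta$, the metric is
\begin{gather}
ds^2=-\frac{\Delta}{\Xi^2\Sigma}(dt-a\sin^2\theta\,d\phi)^2+\frac{\Delta_\theta\sin^2\theta}{\Xi^2\Sigma}\big(a\,dt-(r^2+a^2)d\phi\big)^2+\Sigma\Big(\frac{dr^2}{\Delta}+\frac{d\theta^2}{\Delta_\theta}\Big),\\
\Delta=(r^2+a^2)\Big(1-\frac{r^2}{L^2}\Big)-2Mr+Q^2=\frac{(r-r_n)(r-r_-)(r-r_+)(r_c-r)}{L^2}.
\end{gather}
Here $0<r_-\leq r_+<r_c$ and $r_n=-(r_-+r_++r_c)$. The horizons have $\Omega_j=a/(r_j^2+a^2)$ and $\kappa_j=|\Delta'(r_j)|/[2\Xi(r_j^2+a^2)]$. We set $r_c=1$ and $\eps=r_+-r_-=\sigma r_+$.

We use the polar parameters $(y_+,\mathcal R,\Theta)$ of \cite{DDS}, with $\mathcal R^2=1-\sigma$. Comparing the two forms of $\Delta$ gives
\begin{equation}\label{par}
\begin{aligned}
L^2&=a^2+r_-^2+r_+^2+r_c^2+r_-r_++r_-r_c+r_+r_c,\\
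a^2L^2&=r_-r_+r_c(r_-+r_++r_c)\sin^2\Theta .
\end{aligned}
\end{equation}
So $a<L$, and both depend smoothly on the parameters up to $\sigma=0$. At extremality $\Delta\simeq C(r-r_+)^2$, where
\begin{equation}\label{Cdef}
C=\frac{(r_c-r_+)(r_c+3r_+)}{L^2}<1,\qquad \frac{4a^2}{Cr_+^2}=\frac{\sin^2\Theta}{\sin^2\Theta_\star}.
\end{equation}
We call an extremal black hole with $0<y_+<1$ \emph{slow} if $\Theta<\Theta_\star$ and \emph{fast} if $\Theta>\Theta_\star$. As it is approached, $\kappa_\pm\asymp\eps$ and $\kappa_+/\kappa_-\to1$.

\subsection{Setup of the problem}

For $\Psi=e^{-i\omega t+im\phi}\chi(r)S(\theta)$ the wave equation separates into
\begin{gather}
\ddot\chi+W\chi=0,\qquad W=K^2-\lambda\Delta,\qquad K=\Xi\big[(r^2+a^2)\omega-am\big],\label{rad}\\
-\frac{(\Delta_\theta\sin\theta\,S')'}{\sin\theta}+\frac{\Xi^2(a\omega\sin^2\theta-m)^2}{\Delta_\theta\sin^2\theta}S=\lambda S .\label{ang}
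\end{gather}
A dot denotes $d/d\xi=\Delta\,d/dr$, and we write $K_j=K(r_j)$. For $S$ regular and normalised,
\begin{equation}\label{lam}
\lambda=\int_0^\pi\Big[\Delta_\theta|S'|^2+\frac{\Xi^2(a\omega\sin^2\theta-m)^2}{\Delta_\theta\sin^2\theta}|S|^2\Big]\sin\theta\,d\theta .
\end{equation}
Since $\Delta_\theta\sin^2\theta\leq1\leq\Delta_\theta$, this implies
\begin{equation}\label{lamb}
\begin{aligned}
\Re\lambda&\geq\Xi^2\big[\max(|m|-a|\Re\omega|,0)^2-a^2(\Im\omega)^2\big],\\
|\Im\lambda|&\leq2\,\Xi^2a\,|\Im\omega|\,(|m|+a|\omega|).
\end{aligned}
\end{equation}

We treat the event and cosmological horizons together. Let $x\geq0$ be the distance in $r$ from one of them, and $K_0$ the value of $K$ there. Write $\Delta=x(x+\eps_0)D(x)$, with $\eps_0=\eps$ at $r_+$ and $\eps_0=1$ at $r_c$. A solution is \emph{regular} at that horizon if it is $x^{-\nu_0/2}$ times a smooth function, where $\nu_0=2iK_0/(\eps_0D(0))$. Unless stated otherwise $x=r-r_+$, and then we write
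\begin{equation}
\nu_0=\nu=i(\omega-m\Omega_+)/\kappa_+ .
\end{equation}
A QNM is a nonzero separated solution that is regular at both horizons and at the poles.

Let $\chi_H$ and $\chi_C$ be the Frobenius solutions $(x/\eps_0)^{-\nu_0/2}[1/\Gamma(1-\nu_0)+O(x)]$ at $r_+$ and $r_c$. They are entire in $(\omega,\lambda)$ and continuous in the coefficients of the equation. Each spans the regular solutions unless it vanishes identically, and in that case all solutions are regular at its horizon. The radial QNM condition is therefore the vanishing of $\mathcal W=\chi_H\dot\chi_C-\dot\chi_H\chi_C$.

The constant field is a QNM. We define
\begin{equation}
\beta=\inf\{-\Im\omega/\kappa_-\},
\end{equation}
with the infimum over all other QNMs. Our theorems are statements about $\beta$. We take the link with SCC from \cite{HV} and, for KNdS, from \cite[\S2.3.3]{DDS}: the non-smooth part of a QNM has a square integrable gradient at the Cauchy horizon exactly when $-\Im\omega/\kappa_->1/2$.

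\subsection{Currents and rescalings}

Define $z=\dot\chi/\chi$ and the real currents $G,J$ by $G+iJ=\bar\chi\dot\chi$. Then
\begin{equation}
\dot G=|\dot\chi|^2-\Re W\,|\chi|^2,\qquad \dot J=-\Im W\,|\chi|^2 .
\end{equation}
A \emph{barrier} is an interval on which $\Re W<0$. There $\dot G\geq2\sqrt{-\Re W}\,|J|$. We will use two facts repeatedly.
\begin{itemize}
\item[(G1)] For a nonzero solution, $G$ increases strictly across a barrier.
\item[(G2)] If $W$ is real, $J\neq0$, and $\int\sqrt{-W}\,d\xi$ diverges at the right (left) end of a barrier, then $G\to+\infty$ ($-\infty$) at that end.
\end{itemize}
Where $W\neq0$, choose a branch $p=\sqrt W$ and define the local reflection coefficient $\zeta$ of Liouville-Green theory by
\begin{equation}\label{zeta}
z=-\frac{\dot p}{2p}+ip\,\frac{1-\zeta}{1+\zeta}.
\end{equation}
Equation \eqref{rad} becomes
\begin{equation}\label{ric}
\dot\zeta=-2ip\,\zeta-\tfrac i2E\,(1+\zeta)^2,\qquad E=p^{-1/2}\frac{d^2p^{-1/2}}{d\xi^2}.
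\end{equation}
Hence, as long as $|\zeta|\leq1/2$,
\begin{equation}\label{gron}
\big|\,d|\zeta|/d\xi\,\big|\leq2|\Im p|\,|\zeta|+2|E| .
\end{equation}

Finally, put $x=\rho y$ near either horizon, with $\alpha=\rho/(\rho+\eps_0)$ and $\alpha'=1-\alpha$. Equation \eqref{rad} keeps its form:
\begin{equation}\label{resc}
(\tD\,\partial_y)^2\chi+\tW\chi=0,\qquad\tD=y(\alpha y+\alpha')D(\rho y),\qquad\tW=\frac{W}{(\rho+\eps_0)^2}.
\end{equation}
At $r_c$ the orientation is reversed, so $G$, $J$ and $z$ change sign.

\section{Near-horizon quasinormal modes}\label{S3}

In this section we consider a sequence of subextremal black holes tending to an extremal one with $0<y_+<1$.

\subsection{The near-horizon equation}

Let $\lambda_{\ell m}$, $\ell\geq|m|$, be the eigenvalues of \eqref{ang} on the extremal black hole at $\omega=m\Omega_+$, in increasing order. They are simple. Each therefore continues analytically to nearby frequencies and backgrounds, and we call this branch the $(\ell,m)$ sector. On the extremal black hole define
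\begin{equation}\label{kh}
k=k_m=\frac{2\,\Xi\,r_+m\Omega_+}{C},\qquad h=h_{\ell m}=\frac12+\sqrt{\frac14+\frac{\lambda_{\ell m}}{C}-k_m^2}.
\end{equation}
For bounded $\nu$ and $x=\eps y$, equation \eqref{rad} tends to
\begin{equation}\label{nh}
\big(y(1+y)\chi_y\big)_y+\Big[\frac{(ky-i\nu/2)^2}{y(1+y)}-\frac{\lambda_{\ell m}}C\Big]\chi=0 .
\end{equation}
So, locally uniformly in $y>0$ and $\nu$, and together with derivatives,
\begin{equation}\label{hyp}
\chi_H\to y^{-\nu/2}(1+y)^{\nu/2-ik}\,\frac{{}_2F_1(h-ik,1-h-ik;1-\nu;-y)}{\Gamma(1-\nu)} .
\end{equation}
At large $y$ the solutions of \eqref{nh} behave as $y^{h-1}$ or $y^{-h}$. The coefficient of $y^{h-1}$ in \eqref{hyp} is
\begin{equation}\label{bh}
b(h)=\frac{\Gamma(2h-1)}{\Gamma(h-ik)\,\Gamma(h+ik-\nu)} .
\end{equation}

By \eqref{lamb}, $\lambda_{\ell m}\geq\Xi^2m^2r_+^4/(r_+^2+a^2)^2$. Hence
\begin{equation}\label{BF}
h(h-1)=\frac{\lambda_{\ell m}}C-k^2\geq\frac{\lambda_{\ell m}}{C}\Big(1-\frac{4a^2}{Cr_+^2}\Big).
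\end{equation}
By \eqref{lam}, $\lambda_{\ell m}=0$ only for $\ell=m=0$. For a slow black hole it follows that $h_{00}=1$, that all other $h_{\ell m}$ exceed $1$, and that only finitely many lie below any given bound.

The trial function $\sin^m\theta$ shows that the lower bound on $\lambda_{mm}$ is attained up to $O(m)$. For a fast black hole and large $m>0$, the AdS$_2$ Breitenlohner-Freedman bound is therefore violated:
\begin{equation}\label{delta}
h_{mm}=\tfrac12+i\delta_m,\qquad 0<\delta_m<k_m,\qquad\delta_m\to\infty .
\end{equation}

\subsection{Slow black holes: modes with $\ell\neq0$}\label{S32}

Let the limit be slow and fix a sector with $\ell\neq0$. At first we assume only that $K_+\to0$. Put $\rho=|K_+|+\eps$. For small $x$,
\[
|K|\leq|K_+|+\big(C|k|+O(x)+o(1)\big)x,\qquad \Re\lambda\,\Delta\geq\big(C\lambda_{\ell m}+O(x)+o(1)\big)x^2 .
\]
By \eqref{BF}, $[Y\rho,x_*]$ is a barrier for a fixed large $Y$ and a fixed small $x_*$.

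The solution $\chi_C$ tends to a nonzero solution of the extremal equation with $\omega=m\Omega_+$. This limit has $G<0$ at small $x$. Indeed, if the limiting $K$ vanishes identically, then $W<0$ on $(r_+,r_c)$ and $G(r_c)=0$, so (G1) applies. Otherwise $K_c\neq0$, so $J\neq0$, and (G2) applies because $\sqrt{-W}\,d\xi\asymp dx/x$. After shrinking $x_*$, (G1) gives, late in the sequence,
\begin{equation}\label{Gneg}
G[\chi_C]<0\quad\text{for }Y\rho\leq x\leq x_* .
\end{equation}

Now let $\nu$ lie in a compact set, so that $Y\rho\leq Y'\eps$ for a fixed $Y'$. Normalise the Cauchy data of $\chi_C$ at $y=Y'$. Any subsequential limit solves \eqref{nh} and has $G\leq0$ for all $y\geq Y'$. Since $h>1$, a $y^{h-1}$ term would make $G$ positive at large $y$. The limit is thus a multiple of the $y^{-h}$ solution. That solution does not vanish at $Y'$, because its $G$ increases strictly to zero.

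It follows that the holomorphic function $\mathcal W/(\eps\chi_C|_{y=Y'})$ of $\nu$ converges uniformly to $b(h)$ times a function without zeros. By Hurwitz's theorem, there is exactly one QNM near each of the points
\begin{equation}\label{NHfreq}
\nu=h_{\ell m}+n+ik_m,\qquad n=0,1,2,\dots,
\end{equation}
and the sector contains no other QNM with bounded $\nu$.

\subsection{Modes with $m=\ell=0$}\label{S33}

Here $h=1$ and the previous argument fails. Let $\omega\to0$ with $\omega\neq0$ and $\Im\omega=O(\eps)$. Suppose that $\nu$, bounded or not, stays away from the positive integers. Equation \eqref{ang} depends on $\omega$ only through $\omega^2$, so $\lambda=O(\omega^2)$. For $\chi_H$, the function $v=z+iK$ vanishes at $r_+$ and solves
\begin{equation}\label{veq}
v'=\frac{2iKv-v^2}{\Delta}+\lambda+iK' .
\end{equation}

Multiply \eqref{veq} by $x$ and apply Lemma~\ref{L1} on $|x|\leq c_0\eps$, with $c_0$ small and fixed. In its notation, $d\gtrsim1+|\nu|$, $\|f_1\|=O(c_0|\nu|)$, $\|f_2\|=O(1/\eps)$ and $\|f_0\|=O(\eps|\omega|)$. We get $v=O(|\omega x|)$ on the disc. Beyond it, $\int|\Im K|\,d\xi$ is bounded, because $\int_{c_0\eps}^\infty\eps\,dx/[x(x+\eps)]$ is. So, up to any fixed radius $r_1<r_c$,
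\[
|v(x)|\lesssim|\omega|x+\int_{c_0\eps}^x\frac{|v|^2}{\Delta}\,dx .
\]
Since $\Delta\gtrsim x^2$ and $\omega\to0$, a continuity argument gives $v=O(|\omega|x)$ up to $r_1$.

Thus $z/\omega=-i\Xi(r_+^2+a^2)+O(x)$. On the other hand, $(z/\omega)'=-(W+z^2)/(\omega\Delta)=O(\omega)$ on compact subsets of $(r_+,r_1]$. Letting first $\omega\to0$ and then $x\to0$, and arguing in the same way from $r_c$, we find
\begin{equation}\label{z00}
\frac{z_H(r_1)}\omega\to-i\Xi(r_+^2+a^2),\qquad\frac{z_C(r_1)}\omega\to i\Xi(r_c^2+a^2).
\end{equation}
The limits differ, so these frequencies are not QNMs.

For bounded $\nu$ the same estimate reads
\[
\frac{\chi_H'}{\chi_H}=-\frac{\nu\eps}{2x(x+\eps)}+O\Big(\frac{\eps}{x+\eps}\Big),
\]
and integrates to $\chi_H(r_1)\to1/\Gamma(1-\nu)$. Also $\chi_C\to1$. Hence
\begin{equation}
\frac{\mathcal W}{\omega}\to\frac{i\Xi(r_+^2+r_c^2+2a^2)}{\Gamma(1-\nu)} .
\end{equation}
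The left side is holomorphic in $\nu$, so the maximum principle extends the convergence across the integers. Apart from the constant, the modes are again given by \eqref{NHfreq}, now with $h=1$ and $k=0$.

\subsection{Fast black holes and wiggles}\label{S34}

Fix $y_+$ and $\Theta>\Theta_\star$, and let $\sigma\to0$. Take $\ell=m$ large and fixed, and write $\delta=\delta_m$. We now need the far-region solution, which is set to zero in \cite{DDS}. Only the modulus of its reflection coefficient matters, and this follows from monodromy, as in \cite{Castro}.

At extremality and $\omega=m\Omega_+$, equation \eqref{rad} has regular singular points at $r_+$, $r_c$ and $r_n$. The exponents are $-\frac12\pm i\delta$, $\pm i\vartheta_c$ and $\pm i\vartheta_n$, where
\begin{equation}
\vartheta_c=\frac{\Xi\omega L^2}{2(r_c-r_+)},\qquad\vartheta_n=\frac{\Xi\omega L^2}{2(r_c+3r_+)},\qquad\vartheta_c-\vartheta_n=k .
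\end{equation}
At infinity the solutions behave as $1$ and $r^{-3}$. Since $\Delta$ has no cubic term and $K^2/\Delta$ has no $1/r$ term, the series $1+O(r^{-2})$ meets no obstruction at order $r^{-3}$. The monodromy at infinity is therefore trivial.

Let $f_\pm=x^{-1/2\pm i\delta}(1+O(x))$ be the Frobenius solutions at $r_+$. They are complex conjugates, with $J=\pm C\delta$. As $K_c>0$ we have $J[\chi_C]>0$, so
\[
\chi_C\propto f_++Rf_-,\qquad|R|<1 .
\]
The monodromy about $r_+$ multiplies $f_\pm$ by $-e^{\mp2\pi\delta}$. The monodromy about $r_c$ multiplies $f_++Rf_-$ by $e^{2\pi\vartheta_c}$ and $\bar Rf_++f_-$ by $e^{-2\pi\vartheta_c}$. Their product is conjugate to the inverse monodromy about $r_n$. Taking traces,
\[
-2\,\frac{\cosh2\pi(\vartheta_c-\delta)-|R|^2\cosh2\pi(\vartheta_c+\delta)}{1-|R|^2}=2\cosh2\pi\vartheta_n ,
\]
so that
\begin{equation}\label{refl}
|R|^2=\frac{\cosh2\pi(\vartheta_c-\delta)+\cosh2\pi\vartheta_n}{\cosh2\pi(\vartheta_c+\delta)+\cosh2\pi\vartheta_n}.
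\end{equation}
Since $\delta<k$ we have $\vartheta_c-\delta>\vartheta_n$, and thus $0<|R|\leq2e^{-2\pi\delta}$.

We now match, for $\nu$ in a compact set. The background, $\omega$ and $\lambda$ differ from their extremal values by $O(\eps)$. On $Y\eps\leq x\leq x_*$ the vector $V=(\chi,x\chi')$ therefore obeys
\[
xV'=\big[A_0+O(x+\eps/x)\big]V,
\]
where $A_0$ is constant with eigenvalues $-\frac12\pm i\delta$. These have equal real parts. So the amplitudes of $x^{-1/2\pm i\delta}$ change across the interval by $O(x_*+1/Y)$ times their norm. We evaluate them for $\chi_H$ at $Y\eps$ using \eqref{hyp}, and for $\chi_C$ at $x_*$. Letting $\eps\to0$, and then $Y\to\infty$ and $x_*\to0$, we get
\begin{equation}\label{match}
\eps^{-1/2}\mathcal W=\text{const}\cdot\big[\eps^{-i\delta}\,b(\tfrac12+i\delta)\,R-\eps^{i\delta}\,b(\tfrac12-i\delta)\big]+o(1),
\end{equation}
uniformly in $\nu$, with a nonzero constant.

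Write $\nu=\frac12+i(k-\delta)+s$. For small $s$, equations \eqref{bh} and \eqref{match} turn the QNM condition into
\begin{equation}\label{quant}
\frac{s\,\Gamma(2i\delta-s)}{\Gamma(2i\delta)\Gamma(1-s)}=\eta_m\,\eps^{-2i\delta}+o(1),\qquad
\eta_m=-\frac{R\;\Gamma(\frac12-ik-i\delta)}{\Gamma(-2i\delta)\,\Gamma(\frac12-ik+i\delta)},
\end{equation}
where the error is holomorphic in $s$. The reflection formula for $\Gamma$ gives
\[
|\eta_m|^2=|R|^2\,\frac{2\delta\sinh2\pi\delta}{\pi}\,\frac{\cosh\pi(k-\delta)}{\cosh\pi(k+\delta)},\qquad\text{so}\qquad0<|\eta_m|\leq2\sqrt\delta\,e^{-2\pi\delta}.
\]
For $|s|\leq2|\eta_m|$ the left side of \eqref{quant} is $s+O(|\eta_m|^2\log\delta)$. Take $m$ large and then $\eps$ small. Rouch\'e's theorem gives a root with $|s-\eta_m\eps^{-2i\delta}|<|\eta_m|/4$.

Set $T=\log(1/\sigma)$. We have shown that for each large $m$ there are constants $\varphi_m$ and $T_m$ such that, for $T>T_m$, some QNM has
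\begin{equation}\label{wiggle}
\Big|-\frac{\Im\omega}{\kappa_+}-\frac12-|\eta_m|\cos(2\delta_mT+\varphi_m)\Big|<\frac{|\eta_m|}4 .
\end{equation}
The amplitude $|\eta_m|$ is small, but it does not depend on $\sigma$.

\section{The rest of the KNdS QNM spectrum}\label{S4}

\subsection{Real frequencies}\label{S41}

Let $\omega$, and hence $\lambda$, be real. If $K_+\neq0$, a regular solution satisfies
\begin{equation}\label{inBC}
z=ip+O(\Delta)\ \text{ as }r\to r_+,\qquad p(r_+)=-K_+ .
\end{equation}
The same holds at $r_c$ with $p(r_c)=K_c$, if $K_c\neq0$. We also allow $r_-=r_+$. In that case we assume $K_+\neq0$ and take \eqref{inBC} as the boundary condition.

Suppose there is a mode. The constant $J$ has the sign of $-K_+$ and also that of $K_c$. If $J=0$, then $K\equiv0$ and $G$ vanishes at both horizons. Since $\lambda\geq0$, this forces $\dot\chi=0$ and $\lambda=0$, and the mode is the constant field.

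Otherwise $K=\Xi\omega(r^2-r_0^2)$ with $r_+<r_0<r_c$. Then $m\neq0$ and $\lambda>0$. The quartic $W$ is positive at the four roots of $\Delta$. It is negative at $r_0$ and at $-r_0\in(r_n,r_-)$. So its roots are all real and are ordered as
\begin{equation}
r_n<t_4<t_3<r_-\leq r_+<t_1<t_2<r_c .
\end{equation}

We claim that $W^{-1/2}$ is a convex function of $\xi$ on $(r_+,t_1)$ and on $(t_2,r_c)$. Put $u_i=1/(r-t_i)$, $U_1=\sum u_i=W'/W$ and $U_2=\sum u_i^2$. Then
\begin{equation}\label{gam}
\gamma\equiv\frac{dW^{-1/2}}{d\xi}=-\frac{\Delta U_1}{2\sqrt W},\qquad
\gamma'=\frac{\Delta}{2\sqrt W}\Big[\frac{U_1^2}2+U_2-U_1\frac{\Delta'}{\Delta}\Big],
\end{equation}
where
\[
\frac{\Delta'}\Delta=\frac1{r-r_n}+\frac1{r-r_-}+\frac1{r-r_+}-\frac1{r_c-r}.
\]
\begin{itemize}
\item On $[r_+,t_1)$ we have $U_1<0$. This is because $W'$ has a single zero in $(t_3,t_1)$, and $W'(r_+)=2K_+K'(r_+)-\lambda\Delta'(r_+)<0$. Also $\Delta'/\Delta>-|u_2|$. The bracket in \eqref{gam} therefore exceeds $U_1^2/2+u_2^2-|U_1u_2|>0$.
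\item On $(t_2,r_c]$ we have $U_1>0$ and $u_2>u_1>0$. Since $r_c-r<r-r_n$, we have $\Delta'/\Delta<2u_1$. The bracket therefore exceeds $(U_1-2u_1)^2/2+U_2-2u_1^2>0$.
\end{itemize}
This proves the claim.

On $(r_+,t_1)$, where $\gamma>0$, define
\[
P=\frac{|\dot\chi|^2}{|p|}+|p||\chi|^2-2|J|=\frac{|\chi|^2|z-ip|^2}{|p|}\geq0 .
\]
Differentiating gives $\dot P=\gamma\dot G$, and so
\begin{equation}
\frac d{d\xi}\Big(G-\frac P\gamma\Big)=\frac{P\dot\gamma}{\gamma^2}\geq0 .
\end{equation}
As $r\to r_+$, the quantity $|\chi|^2=J/\Im z$ stays bounded. By \eqref{inBC}, $G\to0$ and $P=O(\Delta^2)$, while $\gamma\asymp\Delta$. Hence $G\geq P/\gamma\geq0$ up to $t_1$. The same argument from $r_c$, with $\xi$ reversed, gives $G(t_2)\leq0$. This contradicts (G1) on $(t_1,t_2)$. \emph{The constant is therefore the only mode with real frequency.}

\subsection{Large frequencies and angular numbers}\label{S42}

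In this subsection and the next, the black holes tend to a slow extremal one. Each carries a QNM with $\Im\omega=O(\eps)$, and we pass to subsequences freely. Put $N=1+|\omega|+|m|+|\lambda|^{1/2}$. By \eqref{lamb},
\begin{equation}\label{ImW}
\Im K=O(\eps),\qquad\Im W=O\big(\eps|K|+\eps N\Delta\big)=O(\eps N).
\end{equation}

Suppose $N\to\infty$. Let $\hat\omega,\hat m,\hat K$ be the limits of $\omega/N,m/N,K/N$, and $\hat\lambda,\hat W$ those of $\lambda/N^2,W/N^2$. All are real, $\hat\lambda\geq0$, and $|\hat\omega|+|\hat m|+\hat\lambda^{1/2}=1$.

If $\hat K(r_0)=0$ for some $r_0\in[r_+,r_c]$, then $\hat\omega=a\hat m/(r_0^2+a^2)$. By \eqref{lamb}, $\hat\lambda\geq\Xi^2\hat m^2r_0^4/(r_0^2+a^2)^2$, and therefore $\hat\lambda>0$. For $r_0=r_+$, slowness gives more:
\begin{equation}\label{slowuse}
\hat K(r_+)=0\quad\Longrightarrow\quad C\hat\lambda>\hat K'(r_+)^2 .
\end{equation}
So $\hat W$ is negative at points of $(r_+,r_c)$ close to any zero of $\hat K$ in $[r_+,r_c]$.

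The quartic $\hat W$ has leading coefficient $\Xi^2\hat\omega^2+\hat\lambda/L^2$, which is positive by \eqref{lamb}. It has no cubic term, and $\hat W'(0)=2M\hat\lambda\geq0$. Thus $\hat W'$ is strictly convex for $r>0$, and there $\hat W$ increases except on at most one interval, which ends in a nondegenerate minimum. Since $\hat W=\hat K^2\geq0$ at the horizons, three cases remain on $[r_+,r_c]$.

\paragraph{Case I: $\hat W>0$ throughout.} Then $\hat K$ has a fixed sign, say positive. Apply Lemma~\ref{L2} from each horizon, with $\rho=1$ and $\tN=N$. At an interior point we get both $z/N\to-i\hat W^{1/2}$ and $z/N\to+i\hat W^{1/2}$. This is impossible.

\paragraph{Case II: $\hat W>0$ except at one interior double zero.} This is the photon sphere. Again $\hat K$ has a fixed sign. Lemma~\ref{L2} gives $\zeta=O(1/N)$ at a fixed distance on either side of the zero, for opposite branches of $p$.

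Let $W_0$ be the nearby minimum of $\Re W$, attained at $r=r_*$, and let $\tau=|r-r_*|$. Then $\Re W-W_0\asymp N^2\tau^2$. Put
\[
\tau_0=\max\big(N^{-1/2},\ \max(-W_0,0)^{1/2}/N\big)\to0 .
\]
For $\tau\geq Y\tau_0$ with $Y$ large, we have $|p|\gtrsim N\tau$, $\Im p=O(\eps/\tau)$ and $E=O(N^{-1}\tau^{-3})$. Since $\eps\to0$, a fixed multiple of $N^{-1}\tau^{-2}$ is a supersolution of \eqref{gron}. Hence $\zeta$ and $\dot p/p^2$ are $O(N^{-1}\tau^{-2})$, uniformly in $Y$. We fix $Y$ so that both are small at $\tau=Y\tau_0$. There are three possibilities.
\begin{itemize}
\item $W_0/N\to+\infty$. The integrals of $|E|$ and $|\Im p|$ over $\tau\leq Y\tau_0$ tend to zero. So $\zeta$ stays small up to $r_*$ from both sides, and we conclude as in Case I.
\item $W_0/N$ converges. In the variable $N^{1/2}(r-r_*)$ the equation has a real limit, which conserves $J$. But the limiting solution has nonzero $J$ of opposite signs at the two points $\tau=Y\tau_0$.
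\item $W_0/N\to-\infty$. In the variable $y=(r-r_*)/\tau_0$ the potential is $\tW=\tau_0^2W$. With $\tN=N\tau_0^2\to\infty$ we have $\tW/\tN^2\to\frac12\hat W''y^2-1$ and $\Im\tW=O(\eps\tN)$. Lemma~\ref{L3}, applied from both sides, gives $G(r_*)>0$ and $G(r_*)<0$.
\end{itemize}

\paragraph{Case III: $\hat W<0$ exactly on an interval $(t_1,t_2)$.} We show that regularity at $r_+$ forces $G>0$ at the midpoint, and that regularity at $r_c$ forces $G<0$ there. An endpoint that is not a horizon is a simple zero, and $\hat W>0$ between it and its horizon. In that case the claim follows from Lemmas~\ref{L2} and \ref{L3}.

Suppose instead that the endpoint is the horizon, so that $K_0/N\to0$. We use \eqref{resc}, with $\rho$ and $\tN$ defined by
\begin{equation}
N^2\rho(\rho+\eps_0)=|K_0|^2+\eps_0^2,\qquad\tN^2=N^2\alpha=\frac{|K_0|^2+\eps_0^2}{(\rho+\eps_0)^2}.
\end{equation}
Then $\rho\to0$. Write $\hat K'$ for the derivative at the horizon. For small $x$,
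\begin{align*}
|K|&\leq|K_0|+\big(|\hat K'|+O(x)+o(1)\big)Nx,\\
\Re\lambda\,\Delta&=\big(\hat\lambda D(0)+O(x)+o(1)\big)N^2x(x+\eps_0).
\end{align*}
Moreover $N^2x(x+\eps_0)\geq Y|K_0|^2$ for $x\geq Y\rho$ and $Y\geq1$. So $[Y\rho,x_*]$ is a barrier for large $Y$ and small $x_*$. At $r_+$ this uses \eqref{slowuse}, and at $r_c$ it uses $x\ll\eps_0$. By (G1) it remains to show that $G>0$ at a large fixed $y$, in the orientation of \eqref{resc}.
\begin{itemize}
\item[(a)] $\tN$ is bounded. Then $\alpha\to0$, $\tN$ has a positive limit, and $\nu_0$ converges. The limit of \eqref{resc} is a Bessel equation. The regular solution tends to a nonzero multiple of $I_{-\nu_0}\big(2\tN(\hat\lambda y/D(0))^{1/2}\big)$. This grows exponentially for every $\nu_0$, so $G>0$ at large $y$.
\item[(b)] $\tN\to\infty$. Then, with limiting values on the right,
\[
\tW/\tN^2\to\big(1\pm\sqrt\alpha\,\hat K'y\big)^2-\hat\lambda D(0)\,y(\alpha y+\alpha').
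\]
If $\alpha\to0$, as always happens at $r_c$, this is linear and decreasing. Otherwise it is a strictly concave quadratic, by \eqref{slowuse}. In both cases it has one positive zero, which is simple. Equation \eqref{ImW} gives $\Im\tW=O(\tN\alpha')$ for bounded $y$. So Lemmas~\ref{L2} and \ref{L3} apply and give $G>0$.
\end{itemize}
All three cases are contradictory. \emph{Hence $N$ is bounded.}

\subsection{Bounded frequencies}\label{S43}

We may now take $m$ fixed and $\omega,\lambda$ convergent, with real limits.

Suppose $K_+$ has a nonzero limit. Lemma~\ref{L2}, with $\rho=\tN=1$, gives $\zeta=O((x+\eps)^2)$ for small $x$. The limit of $\chi_C$ then solves the extremal equation and satisfies \eqref{inBC}. This is excluded by section~\ref{S41}. So $K_+\to0$, and the modes lie in a fixed $(\ell,m)$ sector.

Suppose next that $|\nu|\to\infty$. For $\ell=0$ this is excluded by \eqref{z00}. For $\ell\neq0$, rescale with $\rho=|K_+|+\eps$. Then $\alpha'\to0$ and
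\[
\tD\to Cy^2,\qquad\tW\to(1\pm Cky)^2-C\lambda_{\ell m}y^2,\qquad\Im\tW=O(\alpha').
\]
Lemma~\ref{L2}, with $\tN=1$ and $y$ small, shows that the limiting solution has $J\neq0$. By \eqref{BF} and (G2), $G\to+\infty$ as $y\to\infty$. This contradicts \eqref{Gneg}. \emph{Hence $\nu$ is bounded}, and the modes are among those of sections~\ref{S32} and \ref{S33}.

\subsection{Growing modes}

Consider any subextremal black hole, and a QNM with $\Im\omega>0$. Multiply \eqref{rad} by $\bar\chi/\Delta$, integrate in $r$ and insert \eqref{lam}. The boundary terms vanish. With $\langle\cdot\rangle$ the integral against $|\chi S|^2\sin\theta\,dr\,d\theta$, we find
\[
\langle\mathcal A\rangle\omega^2-2m\langle\mathcal B\rangle\omega+m^2\Big\langle\frac{a^2}\Delta-\frac1{\Delta_\theta\sin^2\theta}\Big\rangle\geq0,
\]
where
\[
\mathcal A=\frac{(r^2+a^2)^2}\Delta-\frac{a^2\sin^2\theta}{\Delta_\theta},\qquad\mathcal B=\frac{a(r^2+a^2)}\Delta-\frac a{\Delta_\theta}.
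\]
The imaginary part gives $m\langle\mathcal B\rangle=\langle\mathcal A\rangle\Re\omega$. The real part then gives $|\omega|^2\langle\mathcal A\rangle\leq m^2a^2\langle1/\Delta\rangle$. The function $\Delta-r^2-a^2$ is decreasing and is negative at $r_+$, so $\Delta\mathcal A\geq r_+^4$. Therefore
\begin{equation}\label{ombound}
|\omega|\leq a|m|/r_+^2 .
\end{equation}
In particular there are no growing modes with $am=0$.

Fix $y_+$, $\sigma>0$ and $m\neq0$. Let $Z$ be the set of triples $(\Theta,\omega,\lambda)$, with $\Theta\in[0,\pi/2]$, that belong to growing modes. By \eqref{ombound} and \eqref{lamb}, $\omega$ and $\Im\lambda$ are bounded on $Z$, and $\Re\lambda$ is bounded below. If $\Re\lambda\to+\infty$, then $\hat W=-\Delta$ and we are in Case III(a) at both horizons. That case did not use the smallness of $\Im\omega$ or $\eps$, so it again gives a contradiction. Hence $Z$ is bounded, and by section~\ref{S41} it is closed.

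For fixed $\Theta$, the points of $Z$ are the common zeros in $\{\Im\omega>0\}\times\mathbb C$ of two holomorphic functions, $\mathcal W$ and the angular Wronskian. A compact analytic subset of this domain is finite. Isolated common zeros of two holomorphic functions of two variables persist under perturbation. So the projection of $Z$ to $[0,\pi/2]$ is open as well as closed. It omits $\Theta=0$, so it is empty. Together with section~\ref{S41} this proves the following.

\begin{proposition}\label{P1}
On every subextremal KNdS black hole, the constant is the only QNM with $\Im\omega\geq0$.
\end{proposition}

\section{Strong Cosmic Censorship in KNdS}\label{S5}

\begin{theorem}\label{T1}
Let a sequence of subextremal KNdS black holes tend to an extremal one with $0<y_+<1$ and $\Theta<\Theta_\star(y_+)$. Let $B>0$ differ from all the numbers $h_{\ell m}+n$, $n=0,1,\dots$, with $h_{\ell m}$ given by \eqref{kh}. Late in the sequence, the QNMs with $\Im\omega\geq-B\kappa_+$ are the constant and one frequency
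\begin{equation}\label{final}
\omega_{\ell mn}=m\Omega_++\kappa_+\big[k_m-i(h_{\ell m}+n)+o(1)\big]
\end{equation}
for each of the finitely many $(\ell,m,n)$ with $h_{\ell m}+n<B$. In particular $\beta\to1$. So $\beta>1/2$ for all subextremal black holes in some open neighbourhood of $\{\sigma=0,\ 0<y_+<1,\ \Theta<\Theta_\star\}$.
\end{theorem}

\begin{proof}
The modes \eqref{final} were constructed in sections~\ref{S32} and \ref{S33}. Suppose a further mode exists along a subsequence. By Proposition~\ref{P1} it has $\Im\omega=O(\eps)$. By sections~\ref{S42} and \ref{S43} we may assume that it lies in a fixed sector and has bounded $\nu$. Sections~\ref{S32} and \ref{S33} show that there is no such further mode.

By \eqref{BF} the smallest value of $h_{\ell m}+n$ is $h_{00}=1$. Since $\kappa_+/\kappa_-\to1$, we get $\beta\to1$. The last statement follows because the sequence was arbitrary.
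\end{proof}

\begin{theorem}\label{T2}
Fix $0<y_+<1$ and $\Theta>\Theta_\star(y_+)$, and let $\sigma=e^{-T}$. Then $\limsup_{T\to\infty}\beta\leq1/2$, and
\begin{equation}
\lim_{T_0\to\infty}\frac1{T_0}\,\big|\{T\in(0,T_0]:\ \beta\geq1/2\}\big|=0 .
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{wiggle}, $\limsup\beta\leq\frac12+\frac54|\eta_m|$ for every large $m$. Since $\eta_m\to0$, the first claim follows.

Let $F_m=\{T>0:\cos(2\delta_mT+\varphi_m)>-\frac12\}$. For $T\notin F_m$, equation \eqref{wiggle} gives $\beta\leq\frac12-\frac14|\eta_m|+o(1)$, which is below $1/2$ for large $T$. Up to a bounded set, $\{\beta\geq1/2\}$ is therefore contained in any finite intersection $F$ of the $F_m$.

The set $F\cap(0,T_0]$ consists of at most $A(1+T_0)$ intervals, where $A$ depends only on $F$. A further set $F_m$ has period $\pi/\delta_m$ and fills two thirds of each period. The upper densities thus satisfy
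\[
\overline{\rm dens}(F\cap F_m)\leq\tfrac23\,\overline{\rm dens}(F)+\pi A/\delta_m .
\]
Since $\delta_m\to\infty$, we can choose $j$ of the sets, one after another, so that their intersection has upper density at most $(3/4)^j$. Now let $j\to\infty$.
\end{proof}

Appendix~\ref{A2} shows that $\beta_{\rm eik}>1/2$ for all small $\sigma$ whenever
\begin{equation}\label{band}
\sin^2\Theta_\star<\sin^2\Theta\leq\tfrac98\sin^2\Theta_\star .
\end{equation}
Combining this with Theorem~\ref{T2} gives our last result.

\begin{corollary}\label{C1}
For every $0<y_+<1$ and every $\Theta$ in the band \eqref{band}, one has $\beta<1/2<\beta_{\rm eik}$ on a set of $T=\log(1/\sigma)$ of density one.
\end{corollary}

In this band the eikonal modes exceed the critical damping only by $O(\sigma)$, while the wiggles of modes with finite $m$ keep a fixed amplitude. The wiggles win once $\sigma$ is small compared with $|\eta_m|$. There is thus no conflict with the data of \cite{DDS} at $\mathcal R\leq0.98$. What fails is the extension of the eikonal boundary up to $\mathcal R=1$.

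\section{Conclusions and Discussions}\label{S6}

The curve \eqref{star} divides the extremal KNdS black holes into two classes. It runs from $\Theta_\star=\pi/6$ for small black holes to $\Theta_\star=0$ in the Nariai limit. Below it $\beta\to1$, and SCC is violated by every black hole close enough to extremality. Above it $\limsup\beta\leq1/2$, and SCC is respected at almost every scale of $\sigma$. Both statements include $y_+<0.1$, where \cite{DDS} did not fix the boundary.

Our analysis has four limits.
\begin{itemize}
\item It does not locate the boundary at finite distance from extremality, where the numerical results of \cite{DDS} remain the best available. The neighbourhood in Theorem~\ref{T1} comes from a compactness argument and has no explicit size.
\item It does not cover the curve $\Theta=\Theta_\star$ itself.
\item It does not decide whether the exceptional set in Theorem~\ref{T2} accumulates at $\sigma=0$. If it does, thin layers of violation could survive above $\Theta_\star$.
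\item It concerns the QNM criterion for a linear, neutral, massless scalar field. Other fields have other near-horizon weights, so their threshold may differ.
\end{itemize}

\appendix
\section{Further details and comparisons with previous work}

\subsection{Three lemmas on the radial equation}\label{A1}

For a power series on $|y|\leq y_0$ let $\|f\|=\sum_j|f^{(j)}(0)|\,y_0^j/j!$. This norm is submultiplicative.

\begin{lemma}\label{L1}
Let $d=\min_{j\geq1}|j-\nu|>0$. Suppose $f_0(0)=0$, $\|f_1\|\leq d/4$ and $\|f_0\|\|f_2\|\leq d^2/16$. Then
\[
yv'=\nu v+f_0+f_1v+f_2v^2
\]
has an analytic solution with $v(0)=0$ and $\|v\|\leq2\|f_0\|/d$.
\end{lemma}

\begin{proof}
On series without constant term, $(y\partial_y-\nu)^{-1}$ has norm $1/d$. So the map $v\mapsto(y\partial_y-\nu)^{-1}(f_0+f_1v+f_2v^2)$ preserves the ball of radius $2\|f_0\|/d$, and has Lipschitz constant at most $1/2$ there.
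\end{proof}

The next two lemmas concern sequences of equations $(\tD\partial_y)^2\chi+\tW\chi=0$, with $\tD$ real for real $y$. The quantities $\xi,p,\zeta,E,G$ are formed from $\tD$ and $\tW$.

\begin{lemma}\label{L2}
Let $\tD=y(\alpha y+\alpha')D$ as in \eqref{resc}. Suppose $D$ and $\tW/\tN^2$ are analytic and converge uniformly on a complex neighbourhood of $[0,y_1]$, with limits that are positive on $[0,y_1]$. Suppose also that $\tN\geq1$, $\tN/\alpha'\to\infty$, and $\Im\tW=O(\tN\alpha')$ on $[0,y_1]$. Choose the branch of $p$ with $\nu_0=-2ip(0)/(\alpha'D(0))$. Then, late in the sequence, the regular solution has
\[
|\zeta|\leq A\,(y+\alpha')^2/\tN
\]
wherever the right side is below $1/2$. The constant $A$ is uniform along the sequence.
\end{lemma}

\begin{proof}
We have $|p|\asymp\tN$, and $\Im p=O(\alpha')$ on $[0,y_1]$. So $|\nu_0|\to\infty$ while $\Re\nu_0$ is bounded, and $d\geq|\nu_0|/2$ in Lemma~\ref{L1}. Moreover
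\[
E/\tD=p^{-1/2}\big(\tD\,(p^{-1/2})'\big)'=O\big((|y|+\alpha')/\tN\big).
\]
Multiply \eqref{ric} by $y/\tD$. On the disc $|y|\leq c_0\alpha'$ we have $-2ipy/\tD=\nu_0(1+O(c_0))$ in norm, and $\|yE/\tD\|=O(\alpha'^2/\tN)$. For a small fixed $c_0$, Lemma~\ref{L1} gives an analytic $\zeta=O(\alpha'^2/\tN)$ with $\zeta(0)=0$. By \eqref{zeta} it belongs to the regular solution, which is unique up to scale since $\nu_0$ is not an integer.

On $[c_0\alpha',y_1]$ we have $\tD\gtrsim y(y+\alpha')$, so
\[
\int|\Im p|\,d\xi\lesssim\int_{c_0\alpha'}^\infty\frac{\alpha'\,dy}{y(y+\alpha')}=\log(1+1/c_0).
\]
Also $\int^y|E|\,d\xi=O((y+\alpha')^2/\tN)$. Gronwall's inequality applied to \eqref{gron} finishes the proof.
\end{proof}

\begin{lemma}\label{L3}
On $[y_0,y_1]$, let $\tD$ converge in $C^2$ to a positive function. Let $\tN\to\infty$ and $\Im\tW=O(\tN)$. Let $\tW/\tN^2$ converge in $C^2$ to a function that is positive on $[y_0,t)$, negative on $(t,y_1]$, and has a simple zero at $t\in(y_0,y_1)$. If $\zeta(y_0)\to0$, then $G(y_1)>0$ late in the sequence.
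\end{lemma}

\begin{proof}
Let $t'$ be the zero of $\Re\tW$ and $\tau=t'-y$. For $\tau\geq Y\tN^{-2/3}$ we have
\[
|p|\asymp\tN\tau^{1/2},\qquad\Im p=O(\tau^{-1/2}),\qquad E=O(\tN^{-1}\tau^{-5/2}).
\]
By \eqref{gron}, $\zeta=O(Y^{-3/2})+o(1)$ at $\tau=Y\tN^{-2/3}$, and $\dot p/p^2=O(Y^{-3/2})$ there. Fix $Y$ so large that $|z/(ip)-1|<1/2$ at this point, and normalise $\chi$ to $1$ there.

In the variable $s=\tN^{2/3}(y-t')$ the equation tends to the real Airy equation $\chi_{ss}=As\chi$ with $A>0$. Every subsequential limit of $\chi$ has $J\neq0$. By (G2) it has $G>0$ at some finite $s>0$. From there to $y_1$ we are in a barrier, and (G1) applies.
\end{proof}

\subsection{The eikonal surface and comparison with \cite{DDS,Hod}}\label{A2}

The eikonal approximation of \cite[\S3.2]{DDS} gives $\beta_{\rm eik}=\lambda_L/(2\kappa_-)$, where $\lambda_L$ is the Lyapunov exponent of the co-rotating equatorial photon orbit. After eliminating the impact parameter, its radius $r$ and exponent satisfy
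\begin{equation}\label{lyap}
r\Delta'=4\Delta+4a\sqrt\Delta,\qquad
\lambda_L^2=\frac{\Delta'^2-2\Delta\Delta''+2\Delta\Delta'/r}{4\,\Xi^2\big(r^2+a^2+a\sqrt\Delta\big)^2}.
\end{equation}

Fix $\Theta>\Theta_\star$ and write $r=r_-+\eps(1+c)/2$. To leading order, $\Delta=C\eps^2(c^2-1)/4$ and $\Delta'=C\eps c$. The first equation in \eqref{lyap} becomes $c/\sqrt{c^2-1}=2a/(\sqrt Cr_+)$. By \eqref{Cdef},
\[
c=\big(1-\sin^2\Theta_\star/\sin^2\Theta\big)^{-1/2}+O(\sigma).
\]
Since $(\Delta'^2-2\Delta\Delta'')'=-2\Delta\Delta'''=48r\Delta/L^2$, integration from $r_-$ gives
\[
\Delta'^2-2\Delta\Delta''=\Delta'(r_-)^2+\frac{2r_+C\eps^3}{L^2}(c+1)^2(c-2)+O(\eps^4).
\]
The remaining terms are
\begin{align*}
2\Delta\Delta'/r&=C^2\eps^3c(c^2-1)/(2r_+)+O(\eps^4),\\
r^2+a\sqrt\Delta&=r_-^2+r_+\eps\,(1+c+Cc/4)+O(\eps^2).
\end{align*}
Inserting these in \eqref{lyap}, we obtain $2\beta_{\rm eik}=1+H\sigma+O(\sigma^2)$ with
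\begin{equation}\label{H}
H=\frac{c(c^2-1)}4+\frac{y_+^2(c+1)^2(c-2)}{(1-y_+)(1+3y_+)}-\frac{r_+^2}{r_+^2+a^2}\Big(1+c+\frac{Cc}4\Big),
\end{equation}
evaluated at extremality. The band \eqref{band} corresponds to $c\geq3$. There $C<1$ gives $H\geq(c^3-6c-4)/4\geq5/4$, so $\beta_{\rm eik}>1/2$ for small $\sigma$.

The leading term agrees with Hod's result $\lambda_L\simeq\kappa_+$ \cite{Hod}. That result and the inequality $\kappa_+<\kappa_-$ do not by themselves give $\beta_{\rm eik}<1/2$, because the correction to $\lambda_L$ is of the same order as $\kappa_--\kappa_+$.

\end{document}
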